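\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\bE{\mathbb E}
\newcommand\cO{\mathscr O}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\cQ{\mathcal Q}
\newcommand\cS{\mathcal S}
\newcommand\cW{\mathcal W}
\newcommand\fX{\mathfrak X}
\newcommand\fY{\mathfrak Y}
\newcommand\fo{\mathfrak o}
\newcommand\hh{\hat h}
\newcommand\ch{\operatorname{ch}}
\newcommand\ach{\widehat{\operatorname{ch}}}
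\newcommand\adeg{\widehat{\deg}\,}
\newcommand\dist{\operatorname{dist}}
\newcommand\Syz{\operatorname{Syz}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\rk{\operatorname{rk}}

\begin{document}
\title{Canonical heights of vector bundles on curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A. Moriwaki asked in 1993 whether the moduli space of semistable vector bundles of degree $0$ on a curve over a number field has a canonical height. We construct one from the flat metrics of Narasimhan and Seshadri and an approximate form of the $p$-adic models of Deninger and Werner. It is a Weil height, extends the N\'eron--Tate height, is compatible with pullbacks and tensor products, and is given by a quadratic form on the weights of the algebraic monodromy group. We also prove a product formula: the height vanishes on a family of syzygy bundles on Fermat curves, including bundles with monodromy group $\mathbf{SL}_2$.
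\end{abstract}

\maketitle

\section{Introduction}

A polystable vector bundle of degree $0$ on a curve over a number field can be examined one place at a time. At an archimedean place it has a flat unitary metric, by the theorem of M. S. Narasimhan and C. S. Seshadri \cite{NS}. At a $p$-adic place the role of this metric is played by a model with strongly semistable reduction on a finite covering of the curve. From such a model C. Deninger and A. Werner \cite{DW} obtain a representation of the fundamental group. R. Kasprowitz \cite{Kas} studied the resulting monodromy groups, with syzygy bundles and other kernel bundles as examples.\medskip

The aim of this paper is to combine all places into a height. For line bundles this is classical: by the theorem of Faltings and Hriljac \cite{Fa1}, the self-intersection of an everywhere flat model computes the N\'eron--Tate height. A. Moriwaki treated higher rank in genus one, where all stable bundles of degree $0$ are line bundles. He asked whether, in any genus, the moduli space $M_X(r,0)$ of semistable bundles of rank $r$ and degree $0$ has a canonical height, and how it is related to the arithmetic second Chern character \cite[Question 9.8]{Mo}. We answer both questions.\medskip

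Let $X$ be a smooth, connected and projective curve of genus $g\geq2$ over $\overline\Q$, and let $E$ be a semistable bundle of degree $0$ on $X$. If $\overline\cE$ is a hermitian vector bundle extending $E$ on a regular model of $X$ over the integers of a number field $K$, we call
$$e(\overline\cE)=-\adeg\ach_2(\overline\cE)/[K:\Q]$$
its energy. Let $h(E)$ be the infimum of these energies. We define
$$\hh(E)=\inf_{f:Y\to X}\frac{h(f^*E)}{\deg f},$$
where $f$ runs over all finite coverings by smooth connected curves, ramified or not.

\begin{thm}\label{main}
The function $\hh$ has the following properties.
\begin{enumerate}
\item It is nonnegative and additive in short exact sequences, and it satisfies $\hh(f^*E)=\deg(f)\,\hh(E)$. On line bundles it is the N\'eron--Tate height for the theta divisor.
\item With $\langle L,M\rangle=\hh(L\otimes M)-\hh(L)-\hh(M)$, one has
$$\hh(E\otimes F)=\rk(F)\,\hh(E)+\rk(E)\,\hh(F)+\langle\det E,\det F\rangle.$$
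\item It is given by a Tate limit: if $E$ is polystable of rank $r$, then
$$\lim_{n\to\infty}\frac{(r+1)!}{n^{r+1}}\,h(S^nE)=\hh(E)+\hh(\det E).$$
\item On $M_X(r,0)(\overline\Q)$ it is a Weil height for the ample theta bundle, and $h-\hh$ is bounded in terms of $X$ and $r$. In particular, $M_X(r,0)$ has only finitely many points of bounded degree and bounded canonical height.
\end{enumerate}
\end{thm}

The quadratic nature of the N\'eron--Tate height becomes a statement about the algebraic monodromy group $G_E$, the Tannaka dual of the category generated by $E$.

\begin{cor}\label{form}
Let $E$ be polystable with $G_E$ connected, and let $T\subset G_E$ be a maximal torus. There is a unique Weyl-invariant quadratic form $q$ on $X^*(T)\otimes\R$ such that the bundle corresponding to any $G_E$-module $V$ has height $\sum_\lambda\dim(V_\lambda)\,q(\lambda)$. The form $q$ is positive semidefinite.
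\end{cor}

The next result describes the local terms. For a model $\cE$ and a finite place $v$ of $K$ above $p$, let $\gamma_v(\cE)$ be the supremum of the amounts by which the normalized energy can be lowered by passing to a covering and changing the model above $v$. Put $w_v=[K_v:\Q_p]\log p/[K:\Q]$.

\begin{thm}\label{local}
Let $E$ be a direct sum of stable bundles of degree $0$ defined over $K$, and let $\overline\cE$ be a model of $E$ with flat metrics. Then
$$\hh(E)=e(\overline\cE)-\sum_v\gamma_v(\cE).$$
If $\cE$ has strongly semistable reduction of degree $0$ at $v$, then $\gamma_v(\cE)=0$. If the model of $X$ is smooth at $v$, the converse holds. If moreover the reduction of $\cE$ is semistable, then $\gamma_v(\cE)\leq Cp^{-2}w_v$, where $C$ depends only on the rank and the genus.
\end{thm}

Bundles with finite monodromy have height zero, but they are not the only ones. Let $m_1,\dots,m_4$ be positive integers with sum $N$, put $\mu_i=m_i/N$, and consider
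$$\cE_\mu=\Syz(x_1^{m_2+m_3},x_2^{m_1+m_3},x_3^{m_1+m_2})(m_1+m_2+m_3)$$
on the Fermat curve $x_1^N+x_2^N+x_3^N=0$ over $\Z$. With $b(x)=\{x\}(1-\{x\})$, where $\{x\}$ is the fractional part, define
$$\delta(\mu)=\frac12\Big(\sum_{i=1}^4b(\mu_i)-\sum_{1\leq i<k\leq3}b(\mu_i+\mu_k)\Big).$$

\begin{thm}\label{fermat}
The generic fibre $E_\mu$ is polystable of degree $0$, and $\hh(E_\mu)=0$. More precisely, for the flat metric and for every prime $p$,
$$e(\overline\cE_\mu)=N^2\sum_{n\geq1}\frac{\Lambda(n)\,\delta(n\mu)}{n^2},\qquad \sum_{v\mid p}\gamma_v(\cE_\mu)=N^2\log p\sum_{k\geq1}\frac{\delta(p^k\mu)}{p^{2k}},$$
where $\Lambda$ is von Mangoldt's function. If $\delta(j\mu)\neq0$ for some $j$ prime to $N$, then $G_{E_\mu}=\mathbf{SL}_2$. This applies to $\Syz(x_1^2,x_2^2,x_3^2)(3)$ for all odd $N\geq5$.
\end{thm}

The last bundle is H. Brenner's example of a semistable bundle with infinitely many reductions that are not strongly semistable \cite{Br}; its $p$-adic reduction is studied in \cite{HW}. Theorem \ref{fermat} says that the local defects of this model add up to exactly its excess in the arithmetic Bogomolov inequality.\medskip

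Heights on moduli spaces of bundles were constructed by C. Gasbarri \cite{Ga1,Ga2}, by means of invariant theory and Arakelov theory on the given curve. What is new here is the exact functoriality. It requires the coverings: the function $h$ is not compatible with pullbacks, see Remark \ref{last}. S. Zhang \cite{Zh} has recently proposed a conjectural construction of canonical heights on parameter spaces from envelopes of local energies, which in our situation uses metrics on $\mathbb P(E)$.

The model for Theorem \ref{fermat} is P. Colmez's product formula for periods \cite{Co}. Its archimedean half is closely related to the formula of A. and Al.\ Zamolodchikov for the Liouville action with three conical points (see \cite{Kal}), and to the formulas of V. Maillot and D. R\"ossler involving derivatives of $L$-functions at $-1$ \cite{MR}. The function $\delta$ is a variant of the function of Han and Monsky from Hilbert--Kunz theory, see \cite{BK}.\medskip

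The paper is organized as follows. The second section introduces lattices, which are models on coverings, and bounds the change of their energy.\medskip

The third section contains the $p$-adic part. Whether every semistable bundle of degree $0$ has potentially strongly semistable reduction is listed as an open question in \cite{XZ}, and we do not need the answer. We construct lattices which are arbitrarily close to being strongly semistable and which stay at bounded distance from each other. They minimize the energy of all tensor constructions at once.\medskip

In the fourth section we deduce the first three parts of Theorem \ref{main}, Corollary \ref{form} and Theorem \ref{local}. The fifth section compares $\hh$ with the Weil height, and the last section proves Theorem \ref{fermat}.

\section{Lattices and their energy}

Fix a totally imaginary number field $K_0$ over whose integers $X$ has a regular semistable model $\fX_0$, with dualizing sheaf $\omega$. Fix a line bundle $\cA$ on $\fX_0$ such that $\cA$ and $\cA\otimes\omega^{-1}$ are relatively ample. Let $a$ be its degree on $X$, and write $\cG(m)=\cG\otimes\cA^m$.

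For a finite extension $K$ of $K_0$, let $\tau:\fX\to\fX_0\otimes\fo_K$ be the minimal resolution. At a place with ramification index $l$ over $K_0$, it replaces each node by a chain of $l-1$ rational curves. We have $R\tau_*\cO=\cO$, and the dualizing sheaf of $\fX$ is the pullback of $\omega$. Pullbacks are usually omitted from the notation. Unless stated otherwise, $E$ is a semistable bundle of rank $r$ and degree $0$ on $X_K$. Stability is always meant geometrically.

\begin{defn}
A \emph{covering} is a finite surjective morphism $Y\to X_K$ from a connected regular curve, whose field of constants $K'$ may be larger than $K$. Put $d(Y)=\deg(Y/X_K)[K:\Q]$. A \emph{lattice} in $E$ is a vector bundle $\cF$ on a normal projective model $\fY\to\fX$ of a covering, together with an identification of its generic fibre with the pullback of $E$. We identify a lattice with its pullbacks. If $\fY$ is regular and $\cF$ carries a hermitian metric, its \emph{energy} is $e(\overline\cF)=-\adeg\ach_2(\overline\cF)/d(Y)$.
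\end{defn}

The energy is invariant under pullback by the projection formula, and $\hh(E)$ is the infimum of the energies of all hermitian lattices in $E$. By semistable reduction \cite{Liu}, finitely many lattices can be realized on one regular model $\fY$ of a Galois covering, whose fibres over $\fo_{K'}$ are reduced divisors with strict normal crossings. We always use such realizations. If $E$ is a quotient of the generic fibre of a vector bundle $\mathcal V$ on $\fY$, then it extends to a quotient bundle of $\mathcal V$ on a modification, namely on the closure of $Y$ in a Grassmannian. In particular, the sum of two lattices is a lattice.

We use the following known facts.

\begin{enumerate}
\item[(E1)] Every hermitian lattice in $E$ has $e\geq0$. This is the arithmetic Bogomolov inequality $2r\hat c_2\geq(r-1)\hat c_1^2$ of \cite{Mo,So}, combined with the Hodge index inequality $\hat c_1^2\leq0$ of \cite{Fa1}.
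\item[(E2)] As a function of the metric, $e$ is Donaldson's functional. If $E$ is polystable, the flat metrics minimize it on every covering \cite{NS,Do}. In degree $0$ it is unchanged by a constant rescaling of the metric.
\item[(E3)] For an exact sequence $0\to\cS\to\cF\to\cQ\to0$ of bundles of any degrees, with the induced metrics, $e(\overline\cF)=e(\overline\cS)+e(\overline\cQ)+\|\beta\|^2$. Here $\beta$ is the Dolbeault representative of the extension class given by the orthogonal splitting, and $\|\beta\|$ is its suitably normalized $L^2$-norm \cite{GS1,Do}. Any metrics on $\cS$ and $\cQ$ and any representative $\beta$ arise in this way.
\item[(E4)] For bundles of degree $0$ and ranks $r,r'$, the usual identities for $\ch_2$ hold \cite{GS1}:
\begin{align*}
e(\overline\cF\otimes\overline\cF')&=r'e(\overline\cF)+re(\overline\cF')+e(\det\overline\cF\otimes\det\overline\cF')\\
&\qquad-e(\det\overline\cF)-e(\det\overline\cF'),\\
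e(S^n\overline\cF)&=\tbinom{n+r}{r+1}e(\overline\cF)+\tbinom{n+r-1}{r+1}e(\det\overline\cF).
\end{align*}
\end{enumerate}

Now fix a finite place $v$ of $K$ above $p$. A \emph{$v$-lattice} is defined like a lattice, but over the local ring of $v$. A given lattice can be changed arbitrarily at finitely many places by gluing. The difference $e(\cG)-e(\cF)$ for two $v$-lattices is defined by completing them in the same way at all other places, and
$$\gamma_v(\cE)=\sup_{\cF}\,(e(\cE)-e(\cF)),$$
the supremum being over all $v$-lattices.

Below, $C$ runs over the components of the fibres of $\fY$ above $v$, and $\pi\in K'$ is a uniformizer at all places above $v$. In degrees and intersection numbers on these fibres, a closed point $y$ has weight $\log\#k(y)$. If $v_C(p)$ is the order of $p$ along $C$, then
\begin{equation}\label{mass}
\sum_Cv_C(p)\deg(\cA|_C)=d(Y)\,a\,w_v.
\end{equation}
For $\cG\subset\cF$ we have
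\begin{equation}\label{diff}
d(Y)\,(e(\cG)-e(\cF))=\ch_2(\cF/\cG),
\end{equation}
where $\ch_2$ is the degree of the localized Chern character. It is additive, and equals $\log\#H^0(Q)$ on a sheaf $Q$ of finite length. On a vector bundle $Q$ on $C$ it equals $\deg Q-\frac12\rk(Q)\,C^2$. If $Q=\cF/\cG$ is locally free over $\cO/p^s$, with $s\in\Q_{>0}$, then
\begin{equation}\label{free}
d(Y)\,(e(\cG)-e(\cF))=s\sum_Cv_C(p)\deg(Q|_C).
\end{equation}
In particular $e(p^s\cF)=e(\cF)$, because $\deg E=0$.

\begin{lemma}\label{var}
Let $\cG\subset\cF$ be $v$-lattices and $Q=\cF/\cG$. Let $Q_{j,C}$ be the restriction of $Q_j=\pi^jQ/\pi^{j+1}Q$ to $C$, modulo torsion. Then $Q_{j,C}$ is a quotient bundle of $\cF|_C$, and
$$d(Y)\,(e(\cG)-e(\cF))\geq\sum_C\sum_{j\geq0}\deg Q_{j,C}.$$
\end{lemma}

\begin{proof}
The sheaf $Q_j$ is a quotient of $\cF/\pi$. The map $Q_j\to\bigoplus_CQ_{j,C}$ has a kernel of finite length and a cokernel supported at the nodes. At a node on $C$ and $C'$, the cokernel is a quotient of both $Q_{j,C}$ and $Q_{j,C'}$. It is therefore a vector space over the residue field, of dimension at most $\frac12(\rk Q_{j,C}+\rk Q_{j,C'})$. Since $-C^2$ is the weighted number of nodes on $C$, the contribution of the cokernel is at most $-\frac12\sum_C\rk(Q_{j,C})\,C^2$. Hence $\ch_2(Q_j)\geq\sum_C\deg Q_{j,C}$, and we sum over $j$.
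\end{proof}

\begin{defn}
Let $t\geq0$ be rational. A $v$-lattice $\cF$ is \emph{$t$-nef} if, for every smooth projective curve $B$ mapping to a fibre above $v$, all quotient bundles of $\cF|_B$ have slope at least $-t\deg(\cA|_B)$. It is \emph{invariant} if it equals all its Galois conjugates over $K(X)$. We write $\dist(\cF,\cG)\leq d$ if $p^{s+d}\cF\subset\cG\subset p^s\cF$ for some $s\in\Q$.
\end{defn}

A $0$-nef lattice is the same as a model on a covering with strongly semistable reduction of degree $0$ in the sense of \cite{DW}. Quotients and sums of $t$-nef lattices are $t$-nef. The tensor product of a $t$-nef and a $t'$-nef lattice is $(t+t')$-nef, because tensor products of nef bundles are nef in every characteristic \cite{Ba}.

\begin{cor}\label{lip}
If $\cF$ is $t$-nef and $\dist(\cF,\cG)\leq d$, then $e(\cG)\geq e(\cF)-rat\,d\,w_v$.
\end{cor}

\begin{proof}
Rescale so that $p^d\cF\subset\cG\subset\cF$. In Lemma \ref{var}, at most $d\,v_C(p)$ terms are nonzero for each $C$, and each is at least $-rt\deg(\cA|_C)$. Now use \eqref{mass}.
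\end{proof}

\section{Almost flat lattices on $p$-adic curves}

In this section everything takes place over the local ring of $v$. It is easy to find $t$-nef lattices with $t$ small. The work lies in keeping them at bounded distance as $t\to0$, and for this we use Galois invariance.

\begin{lemma}\label{exist}
For every rational $t>0$ there is an invariant $t$-nef $v$-lattice in $E$.
\end{lemma}

\begin{proof}
Let $P$ be the bundle of lines in $E$. The class $\zeta=c_1(\cO_P(1))$ is nef with $\zeta^r=0$, and $\zeta+\frac tr\cA$ is ample. Let $Z\subset P$ be a general complete intersection curve for a very ample multiple of this class. On $Z$ the tautological line subbundle of $E$ has degree $-\frac{r-1}rt\deg(\cA|_Z)$.

Given a geometric point $x$ of $X$, choose such curves $Z_1,\dots,Z_r$ successively, so that $Z_i$ avoids all subspaces of the fibre $P_x$ spanned by one point from each earlier curve. On a common covering, the $r$ line bundles then generate $E$ above a neighbourhood of $x$. Finitely many points $x$ give a surjection $\bigoplus L_i\to E$ on some covering.

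The intersection form on a fibre is negative definite modulo the fibre. Hence $L_i$ extends to a $\Q$-line bundle $\cL_i$ that is numerically equivalent to $-\frac{r-1}rt\cA$ on the fibres above $v$. It becomes a line bundle after we extract roots of finitely many local equations. The image of $\bigoplus\cL_i$ is a $t$-nef lattice, and so is the sum of its conjugates.
\end{proof}

Put $c_p=2^rp/(p-1)^2$.

\begin{lemma}\label{ax}
Let $L/k$ be a finite Galois extension of fields of characteristic $0$. Let $|\cdot|$ be a discrete absolute value on $L$ with residue characteristic $p$ and decomposition group $D$. Let $V$ be a $k$-vector space of dimension $r$, and $\|\cdot\|$ the norm of a $D$-stable lattice in $V\otimes L$. Then $V$ has a basis $u_1,\dots,u_r$ with
$$\Big\|\sum a_iu_i\Big\|\geq|p|^{c_p}\max_i\|a_iu_i\|\quad\text{for all }a_i\in L.$$
\end{lemma}

\begin{proof}
Put $c=p/(p-1)^2$. We use the theorem of Ax \cite{Ax}: if $y\in L$, $\rho>0$ and $|\sigma y-y|\leq\rho$ for all $\sigma\in D$, then $y$ is within $|p|^{-c}\rho$ of an element of $k$.

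Suppose that $u_1,\dots,u_i$ satisfy the inequality with exponent $s_i$, where $s_1=0$. Choose $u\in V$ outside their span, and $y=\sum y_ju_j$ with $y_j\in L$ such that $\rho=\|u-y\|$ is minimal. Then $\|\sigma y-y\|\leq\rho$, and so $|\sigma y_j-y_j|\,\|u_j\|\leq|p|^{-s_i}\rho$. By Ax's theorem there are $b_j\in k$ such that $u_{i+1}=u-\sum b_ju_j$ has norm at most $|p|^{-s_i-c}\rho$. Its distance from the $L$-span of $u_1,\dots,u_i$ is still $\rho$. Hence $s_{i+1}=2s_i+c$ is an admissible exponent, and $s_r\leq c_p$.
\end{proof}

The next proposition brings an invariant lattice down to $\fX$. Its constants do not depend on $K$.

\begin{prop}\label{descent}
Let $\cF$ be an invariant $t$-nef $v$-lattice, and let $m\geq t$ be a positive integer. For each generic point $\xi$ of the special fibre of $\fX$, let $\Lambda_\xi$ consist of the vectors in $E\otimes K(X)$ that lie in $\cF$ at the points above $\xi$. Let $d$ be a positive integer such that, at all these points, $p^d\cF$ lies in the span of $\Lambda_\xi$. Then there are an invariant $t$-nef $v$-lattice $\cF'$, and an $(m+3)$-nef $v$-lattice $\cG$ on $\fX$ itself, with
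$$\dist(\cG,\cF')\leq2d+1,\qquad e(\cG)\leq e(\cF)+ra(m+3)(2d+1)w_v.$$
One can always take $d=2^{r+1}+1$.
\end{prop}

\begin{proof}
For the last claim, scale the basis of Lemma \ref{ax} so that $|p|<\|u_i\|\leq1$, and note that $c_p\leq2^{r+1}$. Since $\fX$ is a regular surface, there is a vector bundle $\cG_0$ on $\fX$ with generic fibre $E$ and stalks $\Lambda_\xi$.

\emph{Step 1: $p^d\cF\subset\cG_0$.} Fix a fibre of $\fY$, and let $j$ be minimal with $\pi^j\cF\subset\cG_0$ along it. This gives a nonzero map $\cF/\pi\to\cG_0/\pi$. On a component that is contracted in $\fX$, the source is nef and the target is trivial. There the map vanishes either everywhere or nowhere. As the fibre is reduced and connected, the map is nonzero on some component that is not contracted. Hence $\pi^j$ divides $p^d$.

\emph{Step 2: the lattice $\cF'$.} Put $\cF'=\cF+\cG_0$, so that $\cG_0\subset\cF'\subset p^{-d}\cG_0$. On a curve contracted in $\fX$, both summands are nef. On any other curve in the fibre, $\cF\to\cF'$ is generically an isomorphism. So $\cF'$ is invariant and $t$-nef. The sheaf $\cF'/\cF$ is supported on contracted components, and Lemma \ref{var} gives $e(\cF')\leq e(\cF)$.

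\emph{Step 3: a vanishing statement.} After an unramified base change, let $x$ be a section of $\fX$ through a general point of a given component. If this component is not exceptional for $\tau$, put $V=0$. If it is the member $C_j$ of an exceptional chain $C_1,\dots,C_{l-1}$, put
$$V=\sum_k\min(k,\,l-k,\,j,\,l-j)\,C_k.$$
Then $0\leq V\leq\operatorname{div}(p)$. The divisor $x+V$ has degree $\leq0$ on the exceptional components and degree $\leq2$ on the others. So $\cL=\omega(-m-3)(x+V)$ has degree $\leq0$ on the exceptional components, and degree less than $-m\deg\cA$ on each of the others.

We claim that every map $\cF'\to\cL/p^n$ on $\fY$ is zero. Otherwise, division by a power of $\pi$ gives a nonzero map $\cF'/\pi\to\cL/\pi$ on some fibre. It vanishes on the components where $\cA$ has positive degree, because $\cF'$ is $m$-nef. On each remaining component it is zero or surjective. Connectedness gives a contradiction.

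As $p^d\cG_0\subset p^d\cF'\subset\cG_0$, it follows that $p^d$ kills $\Hom(\cG_0,\cL/p^n)$ after pullback to $\fY$. It then does so on $\fX$, because $\fX$ is normal. By duality on $\fX/p^n$, for all $n$, the module $H^1(\fX,\cG_0(m+3)(-V-x))$ is killed by $p^d$.

\emph{Step 4: the lattice $\cG$.} By Step 3, the global sections of $\cG_0(m+3)(-V)$ generate $p^d$ times its restriction to $x$. Thus the cokernel $T$ of the evaluation map of $\cG_0(m+3)$ satisfies $p^{d+1}T|_x=0$. Near a general point of the chosen component, $T$ is a direct sum of sheaves $\cO/(c)$ with constants $c$. Hence $p^{d+1}T_\xi=0$ for every $\xi$. Also $T$ vanishes on the generic fibre, since $E(m+3)$ is semistable of slope $>2g-1$.

Let $\cG(m+3)$ be the reflexive hull of the subsheaf generated by global sections. It is generically generated by global sections on every component, so $\cG$ is $(m+3)$-nef. Moreover $p^{2d+1}\cF'\subset\cG\subset\cF'$. Corollary \ref{lip}, applied to $\cG$, and Step 2 give the bound for $e(\cG)$.
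\end{proof}

\begin{defn}
A \emph{flat sequence} in $E$ is a sequence of invariant $v$-lattices $\cF_n$, at bounded distance from a fixed lattice, such that $\cF_n$ is $t_n$-nef with $t_n\to0$.
\end{defn}

\begin{thm}\label{flat}
A direct sum of stable bundles of degree $0$ on $X_K$ has a flat sequence. For every flat sequence and every $v$-lattice $\cE$,
$$\gamma_v(\cE)=\lim_n\,(e(\cE)-e(\cF_n))<\infty.$$
\end{thm}

\begin{proof}
For a flat sequence, Corollary \ref{lip} gives $e(\cG)\geq e(\cF_n)-o(1)$ for each fixed $\cG$, and also $e(\cF_n)\geq e(\cF_1)-O(1)$. This proves the second assertion.

For the first, we may assume that $E$ is stable. Let $\pi$ now be a uniformizer of $K$ at $v$. Lemma \ref{exist} and Proposition \ref{descent} give invariant $\frac1n$-nef lattices $\cF_n$, and $4$-nef lattices $\cG_n$ on $\fX$, with $\dist(\cF_n,\cG_n)$ bounded. It suffices to show that a subsequence of the $\cG_n$ stays at bounded distance from a fixed model $\cE$ on $\fX$.

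The bundles $\cG_n/\pi$ have total degree $0$, and the slopes of their quotients on all components are bounded below. The residue field is finite, so they fall into finitely many isomorphism classes. Also, a bundle modulo $\pi^k$ has finitely many lifts modulo $\pi^{k+1}$. By a diagonal argument and Grothendieck's existence theorem, we may pass to a subsequence with $\cG_n/\pi^n\cong\cH/\pi^n$ for a vector bundle $\cH$ on $\fX\otimes\fo_{K_v}$.

The generic fibre $H$ of $\cH$ is semistable. Otherwise $\cH$ has a flat quotient $\cQ$ of negative generic degree. As in Langton's method, let $\cG_n'$ be the reflexive hull of the kernel of $\cG_n\to\cQ/\pi^n$. Now $\ch_2(\cQ/\pi^n)=n\deg(\cQ_{K_v})\log\#k(v)$. So \eqref{diff} gives $e(\cG_n')\leq e(\cG_n)-cn$ with $c>0$. On the other hand $\dist(\cF_n,\cG_n')\leq n+O(1)$, and two applications of Corollary \ref{lip} give
$$e(\cG_n')\geq e(\cF_n)-O(1)\geq e(\cG_n)-O(1).$$
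This is a contradiction.

Rescale $\cG_n$ so that it contains $\cE$ but $\pi\cG_n$ does not. A subsequence of the resulting maps $\cE\to\cH/\pi^n$ converges to a nonzero map $\cE\to\cH$. Since $E$ is stable and $H$ is semistable of the same rank and degree, this map is an isomorphism on generic fibres. Its cokernel is therefore killed by some $\pi^k$. For large $n$ in the subsequence we obtain $\pi^k\cG_n\subset\cE+\pi^{k+1}\cG_n$, and hence $\pi^k\cG_n\subset\cE\subset\cG_n$.
\end{proof}

We turn to the places of good reduction. Let $\fX^+$ be the normalization of $\fX$ in an algebraic closure of $K(X)$. A vector bundle on $\fX^+$ that extends $E$ comes from a finite level, and so it is a lattice.

\begin{prop}\label{good}
Let $E$ be as in Theorem \ref{flat}, let $\fX$ be smooth at $v$, and let $\cE$ be a model of $E$ on $\fX$. If its reduction is not strongly semistable, then $\gamma_v(\cE)>0$. If its reduction is semistable, then
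$$\gamma_v(\cE)\leq r^2(r-1)(2g-2)\frac{c_p}{p-1}\,w_v.$$
\end{prop}

\begin{proof}
Suppose that the $k$-th Frobenius pullback of the reduction has a quotient bundle of negative degree. Let $\pi$ be a uniformizer of $K$. On $\fX^+$ the $p^k$-th power map is an isomorphism $\cO/\pi^{1/p^k}\to\cO/\pi$. It turns the given quotient into a locally free quotient of $\cE/\pi^{1/p^k}$ of negative degree. The kernel is a lattice of smaller energy, by \eqref{free}.

Now let the reduction be semistable. The slopes of the Frobenius pullback of a semistable bundle of rank $\leq r$ differ by at most $(r-1)(2g-2)$, see \cite{SB}. Separable pullbacks preserve semistability. Summing a geometric series, we see that $\cE$ is $t$-nef with $ta=(r-1)(2g-2)/(p-1)$.

By Theorem \ref{flat} it is enough to bound $e(\cE)-e(\cF)$ for invariant $\cF\subset\cE$. We apply Lemma \ref{var} to $Q=\cE/\cF$, with $p^{c_p}\in K'$ and $\pi$ a uniformizer of $K'$. On a contracted component, $\cE$ is trivial and $\deg Q_{j,C}\geq0$. At the generic point of any other component $C$, the bundle $Q_{j,C}$ is the quotient of $\cE/\pi$ by the image $U_j$ of $\cE\cap\pi^{-j}\cF$. The $U_j$ form an increasing sequence with at most $r$ jumps.

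By Lemma \ref{ax}, there is at this generic point a lattice $\cF'$ with a basis in $E\otimes K'(X)$ such that $\cF'\subset\cF\subset p^{-c_p}\cF'$. The corresponding subspaces $U_j'$ are defined over the function field of the special fibre of $\fX\otimes\fo_{K'}$. With $n=c_pv_C(p)$ we have $U_j\subset U'_{j+n}\subset U_{j+n}$. If $U_j=U_{j+n}$, then $Q_{j,C}$ is therefore the pullback of a quotient of the reduction of $\cE$, and its degree is $\geq0$. There remain at most $rn$ values of $j$, and for these $\deg Q_{j,C}\geq-rt\deg(\cA|_C)$. We conclude by \eqref{mass}.
\end{proof}

\section{The canonical height and the algebraic monodromy group}

We now assemble the local results.

\begin{proof}[Proof of Theorem \ref{local}]
Any lattice agrees with $\cE$ at almost all places, and the changes at different places can be made independently. Together with (E2) this gives the formula for $\hh(E)$. The series converges by (E1). Corollary \ref{lip} with $t=0$ shows that a $0$-nef lattice has $\gamma_v=0$. The remaining assertions are Proposition \ref{good}.
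\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts 1 to 3]
(1) Nonnegativity is (E1). The formula for pullbacks holds because the coverings that factor through $f$ are cofinal.

Let $0\to E'\to E\to E''\to0$ be an exact sequence of semistable bundles of degree $0$. A hermitian lattice in $E$ induces hermitian lattices in $E'$ and $E''$, so $\hh(E)\geq\hh(E')+\hh(E'')$ by (E3). Conversely, take hermitian lattices in $E'$ and $E''$ on a common model. Divide the first by an integer, so that the extension class becomes integral. Then multiply its metric by a small constant, so that $\|\beta\|$ becomes small. Neither step changes its energy, and (E3) gives the opposite inequality. The same construction shows that $h(E)\leq h(E')+h(E'')$.

A line bundle of degree $0$ has a $0$-nef lattice at every place, as in the proof of Lemma \ref{exist}. So $\hh$ is the energy of an everywhere flat model, which is the N\'eron--Tate height by \cite{Fa1}.

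(2) By additivity we may assume that $E$ and $F$ are stable. Tensor products, symmetric powers and determinants of flat sequences are again flat sequences. By Theorem \ref{flat}, the identities (E4) therefore hold with $\gamma_v$ in place of $e$. These operations also preserve flat metrics. By Theorem \ref{local}, the identities (E4) hold for $\hh$. This proves (2), and also
\begin{equation}\label{sym}
\hh(S^nE)=\tbinom{n+r}{r+1}\hh(E)+\tbinom{n+r-1}{r+1}\hh(\det E)
\end{equation}
for polystable $E$.

(3) As $h\geq\hh$, the lower bound follows from \eqref{sym}. Let $\epsilon>0$ and let $\cE$ be a model on $\fX$. At a large finite set $\Sigma$ of places, replace $\cE$ by late terms of flat sequences. With the flat metric we obtain a hermitian lattice $\overline\cF$, invariant and $1$-nef at $\Sigma$, such that $e(\overline\cF)\leq\hh(E)+\epsilon$ and $e(\det\overline\cF)\leq\hh(\det E)+\epsilon$.

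Apply Proposition \ref{descent} to the invariant $n$-nef lattices $S^n\cF$ at the places in $\Sigma$. Here $d$ can be chosen independently of $n$. Indeed, let $b_i$ be a basis of the integral closure $B$ of $\cO_{\fX,\xi}$ in $K(Y)$, and let $b_i^*$ be the dual basis for the trace. Every vector $u$ satisfies $u=\sum b_i^*\operatorname{Tr}(b_iu)$, so it suffices that $p^db_i^*\in B$ for all $i$. As $S^nE$ has rank $O(n^{r-1})$, we get $h(S^nE)\leq e(S^n\overline\cF)+O(n^r)$. Now use (E4) and let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{form}]
The group $G_E$ is reductive. By additivity, $\hh$ is a linear form on its real representation ring $\R[X^*(T)]^W$. Let $I$ be the ideal of elements of rank $0$. For virtual representations $x,y$ of rank $0$ we have $\hh(xy)=\langle\det x,\det y\rangle$ and $\det(xy)=1$. Hence $\hh$ vanishes on $I^3$ and extends to the $I$-adic completion. The map $\lambda\mapsto\exp(\lambda)$ identifies this completion with $\prod_kS^k(X^*(T)\otimes\R)^W$.

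By \eqref{sym} and Theorem \ref{main}(2), the Adams operation $\psi^2V=2S^2V-V\otimes V$ multiplies $\hh$ by $4$. It acts on the $k$-th factor by $2^k$. So $\hh$ factors through the projection to the factor with $k=2$. A linear form on that factor is the same as an invariant quadratic form, which gives existence and uniqueness of $q$.

By invariance, $q$ is the orthogonal sum of a form on $X^*(G_E)\otimes\R$ and of multiples of the Killing forms of the simple factors. Apply $\hh\geq0$ to the characters of $G_E$ and to the simple ideals of its Lie algebra. This shows that all the summands are positive semidefinite.
\end{proof}

\section{Comparison with the Weil height}

In this section we prove Theorem \ref{main}(4). Let $\Theta$ be the ample line bundle on $M_X(r,0)$ given by the divisor of those $E$ with $H^0(E\otimes\omega^{1/2})\neq0$, for a theta characteristic $\omega^{1/2}$; see \cite{DN}. Let $h_\Theta$ be a Weil height for it. All constants below are independent of $E$ and $K$, and we may enlarge $K_0$.

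Under the direct sum morphisms, $\Theta$ pulls back to the product of the theta bundles. So $h_\Theta$ is additive up to $O(1)$. Since $\hh$ is additive and $h$ is subadditive, it suffices to prove
\begin{equation}\label{two}
h(E)\leq h_\Theta(E)+O(1),\qquad\hh(E)\geq h_\Theta(E)-O(1)
\end{equation}
for stable $E$.

\begin{lemma}\label{family}
There are a smooth projective variety $S$ and a family $\bE$ of semistable bundles of rank $r$ and degree $0$ on $X\times S$ which contains every stable one. There are also finitely many bundles $W_i$ on $X$, of the same rank $2l$ and with determinant $\omega^l$, such that for each $s\in S$ some $\bE_s\otimes W_i$ has no cohomology.
\end{lemma}

\begin{proof}
We use the Hecke correspondence of Narasimhan and Ramanan. Fix $x\in X$. Let $S$ parametrize the stable bundles $U$ of rank $r$ and degree $1$ together with a quotient $U\to k(x)$, and let $\bE$ be the family of kernels. Subsheaves of $U$ of smaller rank have degree $\leq0$, so the kernels are semistable. Conversely, a bundle that contains a stable $E$ with colength one is stable.

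By \cite{Fa2}, for each semistable $E$ there is a bundle $W$, of some rank $l$, with $H^*(E\otimes W)=0$. Let $P$ be an $l$-th root of $\omega^l\otimes\det(W)^{-2}$. For a general line bundle $P'$ of degree $0$, the bundle $W\otimes(P'\oplus PP'^{-1})$ has the same property, and its determinant is $\omega^l$. By quasi-compactness finitely many such bundles suffice. Taking direct sums of copies makes their ranks equal.
\end{proof}

Extend the $W_i$ to hermitian bundles $\overline\cW_i$ on $\fX_0$. After adjusting their metrics, and their stalks at the vertical generic points, we may assume that $\det\overline\cW_i\cong\overline\omega^{\,l}$. Choose a hermitian metric on $\bE$. Taking a closure in a Quot scheme, we find a flat projective model $\mathfrak S$ of $S$ such that $\bE$ extends to a coherent sheaf on $\fX_0\times\mathfrak S$ which is flat over $\mathfrak S$.

Let $\lambda$ denote the determinant of cohomology with its Quillen metric. By Grothendieck--Riemann--Roch, $\lambda(\bE\otimes\cW_i)^{-1}$ and the pullback of $\Theta^{2l}$ agree on $S$ up to torsion. So for $s\in S(K)=\mathfrak S(\fo_K)$ with stable generic fibre $E$,
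\begin{equation}\label{weil}
h_\Theta(E)=-\frac{\adeg\lambda(\overline\bE_s\otimes\overline\cW_i)}{2l\,[K:\Q]}+O(1).
\end{equation}
Let $\overline\cG$ be a hermitian model of $E$ on $\fX$. Because of the choice of the determinants, the arithmetic Riemann--Roch theorem \cite{GS2} gives
\begin{equation}\label{arr}
\adeg\lambda(\overline\cG\otimes\overline\cW_i)=2l\,\adeg\ach_2(\overline\cG)+r\,\adeg\lambda(\overline\cW_i).
\end{equation}
The last term is a constant times $[K:\Q]$. The lines $\lambda(\overline\cG\otimes\overline\cW_i)$ and $\lambda(\overline\bE_s\otimes\overline\cW_i)$ have the same generic fibre, so the difference of their degrees is a sum of local terms $\iota_v(\overline\cG)$ over all places. Thus
\begin{equation}\label{index}
e(\overline\cG)=h_\Theta(E)-\frac1{2l\,[K:\Q]}\sum_v\iota_v(\overline\cG)+O(1).
\end{equation}
Each $\iota_v$ is independent of $i$. At an archimedean place this follows from \eqref{arr}, applied to the two metrics. At a finite place, $\iota_v$ is the Euler characteristic of $\cW_i$ tensored with a virtual sheaf on the fibre, which depends only on the rank and the determinant of $\cW_i$.

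\begin{lemma}\label{bound}
If the metric of $\overline\cG$ is flat, then $e(\overline\cG)\geq h_\Theta(E)-O(1)$.
\end{lemma}

\begin{proof}
Let $\theta_i$ be the canonical section of $\lambda(\bE\otimes\cW_i)^{-1}$. These sections have no common zero on $S$, so the ideal that they generate on $\mathfrak S$ contains a positive integer $N_1$. At a finite place $v$, choose $i$ such that the order of $\theta_i(s)$ is at most that of $N_1$. Then $E\otimes W_i$ has no cohomology, and the integral groups $H^0$ vanish. Hence
$$\iota_v=\log\#H^1(\bE_s\otimes\cW_i)_v-\log\#H^1(\cG\otimes\cW_i)_v\leq\log\#(\fo_{K_v}/N_1).$$

At a complex embedding, the contribution is $\log\|\theta_i\|_{\rm flat}-\log\|\theta_i\|_{\bE_s}$, the norms being the Quillen norms for the two metrics. By compactness of $S(\C)$ we can choose $i$ such that the second norm is bounded away from $0$. The first norm is a continuous function on the compact space of unitary representations of the fundamental group \cite{Qu}, and so it is bounded. Altogether $\sum_v\iota_v\leq O([K:\Q])$, and \eqref{index} applies.
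\end{proof}

\begin{proof}[Proof of \eqref{two}]
Let $\cE$ be the reflexive hull of $\tau^*\bE_s$, with the metric of $\bE_s$. Locally over $\fX_0\otimes\fo_K$, the sheaf $\tau^*\bE_s$ is a quotient of a free sheaf, and its map to $\cE$ has a cokernel of finite length. Hence $R^1\tau_*\cE=0$. The map $\bE_s\to\tau_*\cE$ is injective with a cokernel of finite length. So all $\iota_v(\overline\cE)$ are nonnegative, and \eqref{index} gives the first inequality.

There is an integer $N_2$, independent of $s$, such that away from $N_2$ the model $\fX_0$ is smooth and $\bE$ is a family of semistable vector bundles. At each $v\mid N_2$, apply Proposition \ref{descent} with $m=1$ to a late term of a flat sequence. This gives a $v$-lattice on $\fX$ with $\gamma_v=O(w_v)$. Glue these lattices to $\cE$, and give the resulting model $\cG$ the flat metric. By Proposition \ref{good},
$$\sum_v\gamma_v(\cG)=O\Big(\log N_2+\sum_p\frac{\log p}{p^2}\Big)=O(1).$$
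Theorem \ref{local} and Lemma \ref{bound} now give the second inequality.
\end{proof}

\section{The height of syzygy bundles on Fermat curves}

To prove Theorem \ref{fermat}, we bound the local terms from below and the energy from above by the same series. The inequality $\hh\geq0$ then forces equality everywhere.

We regard all Fermat curves as coverings of the line $z_1+z_2+z_3=0$, by $z_i=x_i^N$. In this section all degrees, energies and intersection numbers are divided by the degree $N^2$ of this covering, so that they depend only on $\mu$. Put
$$\alpha_1=\mu_2+\mu_3,\qquad\alpha_2=\mu_1+\mu_3,\qquad\alpha_3=\mu_1+\mu_2.$$
Then $\cE_\mu$ is the bundle of triples $u$ with $\sum u_iz_i^{\alpha_i}=0$, twisted to have degree $0$. This makes sense for all rational $\alpha_i\geq0$, and we use the $\alpha_i$ as coordinates. Let $\Delta$ be the open simplex on which all $\mu_i$ are positive. The function $\delta$ vanishes on $\Delta$, since there both sums in its definition equal $2\sum_{i<k\leq4}\mu_i\mu_k$. We write $\gamma_p=\sum_{v\mid p}\gamma_v$.\medskip

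We first realize $\cE_\mu$ as a Hodge bundle, using the classical hypergeometric integrals; compare \cite{DM,EKZ}. Let $\mu\in\Delta$ have exact denominator $N$, and work on the Fermat curve over $\Z[1/N,\zeta_N]$. Choose linear forms $t_i$ in the $z_i$ with $t_2-t_3=z_1$, $t_3-t_1=z_2$ and $t_1-t_2=z_3$. Consider the family of curves
$$w^N=\prod_{i=1}^3(t-t_i)^{N\mu_i}.$$
The stable model of the line marked by $t_1,t_2,t_3,\infty$ has nodes $uv=x_i^N$. By Abhyankar's lemma, its normalization in this covering is a semistable curve.

Let $A$ be the part of its Jacobian on which the covering group acts by faithful characters. Since $N$ is invertible, $A$ is a semiabelian scheme and a direct factor up to \'etale isogeny. The nodes have nontrivial stabilizers, because $\alpha_i\notin\Z$. So no faithful character occurs in the homology of the dual graphs, and $A$ is an abelian scheme. For $j\in(\Z/N)^\times$, let $\omega_j$ be the summand of its Hodge bundle that transforms like $w^j$.

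For $0<x<1$ put $\ell(x)=\log(\Gamma(x)/\Gamma(1-x))$. For $x,y>0$ with $x+y<1$ we have the complex beta integral
$$B(x,y)=\int_\C|t|^{2x-2}|1-t|^{2y-2}=\pi\exp(\ell(x)+\ell(y)-\ell(x+y)).$$

\begin{lemma}\label{hodge}
We have $\omega_1\cong\cE_\mu$, and the Hodge metric on it is flat. Moreover $\deg\omega_j=\delta(j\mu)$ and $\rk\omega_j+\rk\omega_{-j}=2$. On the chart $x_3=1$, the Gram matrix of the syzygies
$$\kappa=(0,z_3^{\alpha_3},-z_2^{\alpha_2}),\qquad\kappa'=(z_2^{\alpha_2},-z_1^{\alpha_1},0)$$
tends to $\operatorname{diag}(B(\mu_2,\mu_3),B(\mu_1,\alpha_1))$ as $z_1\to0$, locally uniformly in $\mu\in\Delta$.
\end{lemma}

\begin{proof}
Put $\nu_i=\{j\mu_i\}$ and $n=\nu_1+\dots+\nu_4\in\{1,2,3\}$. Where $z_1z_2z_3\neq0$, the bundle $\omega_j$ has the basis $t^k\prod_{i\leq3}(t-t_i)^{\nu_i-1}dt$ with $0\leq k\leq2-n$. This gives the ranks. If $n=1$, then $\omega_j$ is a whole eigenspace of the de Rham cohomology, so its metric is flat. We normalize the metric by integrating over the $t$-plane.

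To a syzygy $u$ we attach the form
$$\eta(u)=z_1^{-\alpha_1}z_2^{-\alpha_2}z_3^{-\alpha_3}\sum_iu_iz_i^{\alpha_i}\frac{w\,dt}{t-t_i}.$$
This is an isomorphism $\cE_\mu\to\omega_1$ where $z_1z_2z_3\neq0$. For $x_3=1$,
\begin{align*}
\eta(\kappa)&=z_1^{1-\alpha_1}(t-t_1)^{\mu_1}(t-t_2)^{\mu_2-1}(t-t_3)^{\mu_3-1}dt,\\
\eta(\kappa')&=(t-t_1)^{\mu_1-1}(t-t_2)^{\mu_2-1}(t-t_3)^{\mu_3}dt.
\end{align*}
Substitute $t=t_3+z_1t'$ in the first form and $t=t_2+t'$ in the second. Dominated convergence gives the limits of the norms. The mass of the first form concentrates at one point, so the inner product tends to $0$. These estimates are locally uniform in $\mu$. The Hodge metric of an abelian scheme is nondegenerate everywhere. Hence $\eta$ is an isomorphism also at the generic points of the divisors $x_i=0$. It is thus an isomorphism in codimension one, and so everywhere.

For $n=1$ and $n=3$, both $\deg\omega_j$ and $\delta(j\mu)$ vanish. For $n=2$ put $y_{ik}=1-\nu_i-\nu_k\neq0$, for $i<k\leq3$. The same substitutions show that the basis form has norm of order $|t_i-t_k|^{-\max(0,y_{ik})}$ near $t_i=t_k$. It is homogeneous of degree $-\nu_4$. Therefore
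$$\deg\omega_j=\nu_4-\sum\max(0,y_{ik})=\tfrac12\Big(1-\sum|y_{ik}|\Big).$$
This equals $\delta(j\mu)$, because $b(\nu_i+\nu_k)=|y_{ik}|-y_{ik}^2$ and $\sum b(\nu_i)=1-\sum y_{ik}^2$.
\end{proof}

\begin{prop}\label{tame}
Suppose that $p\nmid N$. For each $n$ there is a lattice $\cF_n$ with $\cE_\mu\subset\cF_n\subset p^{-1}\cE_\mu$ and
$$e(\cE_\mu)-e(\cF_n)=\log p\sum_{k=1}^np^{-2k}\delta(p^k\mu).$$
\end{prop}

\begin{proof}
Fix $v\mid p$, and let $\fX$ be the smooth Fermat curve over its local ring. Let $R$ be the $p$-adic completion of the ring of an affine open subset of $\fX^+$. It is a perfectoid ring. Let $R^\flat$ be its tilt, with Frobenius automorphism $\varphi$. Put $\varpi=(p,p^{1/p},\dots)$, so that $R^\flat/\varpi=R/p$.

We use the following consequence of prismatic Dieudonn\'e theory, see \cite{BS} and \cite[\S4.5]{AL}. The first prismatic cohomology of $A_R$, reduced modulo $p$, is a finite projective $R^\flat$-module $M$ with $\varphi^*M/\varpi=H^1_{\rm dR}(A_R)/p$. It has an injective Frobenius $\varphi^*M\to M$, whose cokernel is the Hodge bundle modulo $p$. All of this is functorial in $A$ and $R$.

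The eigenspaces $M_j$ have rank $2$, and we get exact sequences
$$0\to\varphi^*M_j\to M_{pj}\to\omega_{pj}/p\to0.$$
As $\omega_1$ has rank $2$, we have $M_1/\varpi\cong\cE_\mu/p$. Put $M^{(k)}=(\varphi^{-k})^*M_{p^k}$. Then
$$M^{(k-1)}\subset M^{(k)}\subset\varpi^{-1/p^k}M^{(k-1)},$$
and both quotients are finite projective over $R/p^{1/p^k}$. The first quotient $Q_k$ has $k$-th Frobenius pullback $\omega_{p^k}/p$.

Since $\sum_{k\geq1}p^{-k}\leq1$, all $M^{(k)}$ lie in $\varpi^{-1}M_1$. The isomorphism $\varpi^{-1}M_1/M_1\cong p^{-1}\cE_\mu/\cE_\mu$ turns them into sheaves $\cE_\mu=\cF_0\subset\cF_1\subset\dots\subset p^{-1}\cE_\mu$, which glue over $\fX^+$. By the displayed inclusions, $p^{-1}\cE_\mu/\cF_k$ has a finite filtration whose quotients are locally free over rings $\cO/p^s$. So it has projective dimension at most one, and $\cF_k$ is a vector bundle. Thus $\cF_k$ is a lattice.

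On each component of the special fibre of a sufficiently large covering, $\deg Q_k=p^{-k}\deg\omega_{p^k}$. By \eqref{free} and Lemma \ref{hodge}, $e(\cF_{k-1})-e(\cF_k)=p^{-2k}\delta(p^k\mu)\,w_v$. We sum over $k$ and over $v\mid p$.
\end{proof}

The primes dividing $N$ and the archimedean place are both treated by varying $\mu$. Let $D_i$ be the divisor $z_i=0$ on the line over $\Z$; these three divisors are disjoint. Let $\mu'$ be obtained from $\mu$ by replacing $\alpha_1$ by $\alpha_1+s$, with $s>0$ rational. The map $u\mapsto(u_1,z_1^su_2,z_1^su_3)$ exhibits $\cE_{\mu'}(\frac s2D_1)$ as the pushout of $\cE_\mu$ along $\cS\to\cS(sD_1)$, where $\cS$ is the line subbundle $u_1=0$.

Now let $\overline\cF$ be any hermitian lattice in $E_\mu$. Let $\overline\cS$ be its subbundle $u_1=0$, and $\overline\cQ$ the quotient. The same pushout and twist give a lattice $\cF'$ in $E_{\mu'}$, and this operation preserves inclusions. Choose a smooth metric on $\cO(D_1)$ whose canonical section has norm $\leq1$ everywhere and norm $1$ outside a small disc around $D_1$, and whose curvature $\nu$ is a probability measure. Metrize $\cF'$ as in (E3), using $\overline\cS+\frac s2\overline D_1$, $\overline\cQ-\frac s2\overline D_1$ and the image $\beta'$ of $\beta$. Then $\|\beta'\|\leq\|\beta\|$, and
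\begin{equation}\label{push}
e(\overline\cF')=e(\overline\cF)+\frac s2(\overline\cQ-\overline\cS)\cdot\overline D_1-\frac{s^2}4\overline D_1^2+\|\beta'\|^2-\|\beta\|^2.
\end{equation}
The same applies to $\alpha_2$ and $\alpha_3$.

\begin{prop}\label{finite}
For all rational $\mu\in\Delta$ and all primes $p$,
$$\gamma_p(\cE_\mu)\geq\log p\sum_{k\geq1}p^{-2k}\delta(p^k\mu).$$
\end{prop}

\begin{proof}
Choose $\tilde\mu\in\Delta$ close to $\mu$, with denominator prime to $p$ and with all $\tilde\alpha_i<\alpha_i$. Push out both $\cE_{\tilde\mu}$ and the lattice $\cF_n$ of Proposition \ref{tame} three times, so as to obtain lattices in $E_\mu$. At each stage the subbundles of the two lattices differ by a divisor between $0$ and $\operatorname{div}(p)$, and so do the quotients. By \eqref{push}, a step of size $s$ changes the difference of the two energies by at most $\frac s2\log p$. Let $\tilde\mu\to\mu$ and then $n\to\infty$, using that $\delta$ is continuous.
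\end{proof}

Put $L(x)=\int_0^x\ell$ and $\Phi(\mu)=\frac12\big(\sum_{i=1}^4L(\mu_i)-\sum_{i=1}^3L(\alpha_i)\big)$.

\begin{prop}\label{arch}
For rational $\mu\in\Delta$, the energy $e(\mu)$ of $\cE_\mu$ with the flat metric satisfies $e(\mu)\leq\Phi(\mu)$.
\end{prop}

\begin{proof}
Apply \eqref{push} to $\cE_\mu$ with the flat metric. The sections $\kappa$ and $\kappa'$ generate $\cS$ and $\cQ$ along all of $D_1$. Hence
$$(\overline\cQ-\overline\cS)\cdot\overline D_1=\int\log\frac{\|\kappa\|_\cS}{\|\kappa'\|_\cQ}\,d\nu.$$
By Lemma \ref{hodge}, as the disc shrinks, half of this number tends to
$$\frac14\log\frac{B(\mu_2,\mu_3)}{B(\mu_1,\alpha_1)}=\frac14\big(\ell(\mu_2)+\ell(\mu_3)-\ell(\mu_1)-\ell(\mu_4)-2\ell(\alpha_1)\big)=\frac{\partial\Phi}{\partial\alpha_1},$$
uniformly on compact subsets of $\Delta$. Fix such a subset and $\epsilon>0$. By (E2) and \eqref{push}, there is a constant $C$ with
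$$e(\mu')\leq e(\mu)+s\Big(\frac{\partial\Phi}{\partial\alpha_1}(\mu)+\epsilon\Big)+Cs^2$$
for $\mu,\mu'$ in this subset, and similarly for $\alpha_2$ and $\alpha_3$.

For rational $0<c<1$, let $\mu_c\in\Delta$ be the point with coordinates $c\alpha_i$. Join $\mu_c$ to $\mu$ by finer and finer increasing staircase paths along the segment between them. This gives $e(\mu)-\Phi(\mu)\leq e(\mu_c)-\Phi(\mu_c)$. As $c\to0$, we have $\Phi(\mu_c)\to\frac12L(1)=0$.

For $\alpha=0$ the bundle is trivial, and a constant metric has energy $0$. Push it out three times, using three fixed disjoint discs. Each step leaves the data on the other two discs and divisors unchanged. So \eqref{push} and (E2) give $e(\mu_c)\leq O(c)$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fermat}]
The bundle $E_\mu$ is polystable because it has a flat metric. Kummer's Fourier series for $\log\Gamma$ gives
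$$\ell(x)=\frac2\pi\sum_{n\geq1}\frac{\log n+c_0}n\sin2\pi nx$$
with a constant $c_0$, while $b(x)=\pi^{-2}\sum_{n\geq1}n^{-2}(1-\cos2\pi nx)$. Integrate the first series and use $\log n=\sum_{d\mid n}\Lambda(d)$. We obtain
$$L(x)=c_0\,b(x)+\sum_{n\geq1}\frac{\Lambda(n)}{n^2}\,b(nx).$$
Since $\delta(\mu)=0$, this shows that $\Phi(\mu)=\sum_n\Lambda(n)\delta(n\mu)/n^2$. By Theorem \ref{local} and Propositions \ref{finite} and \ref{arch},
$$0\leq\hh(E_\mu)/N^2=e(\mu)-\sum_p\gamma_p(\cE_\mu)\leq\Phi(\mu)-\Phi(\mu)=0.$$
Hence the height vanishes, and equality holds in both propositions.

It remains to determine $G_{E_\mu}$. Over $\C$ it is the Zariski closure in $\mathbf{SL}_2$ of the unitary monodromy. Suppose that it is a proper subgroup. Then the projective monodromy group of the hypergeometric local system on the punctured line is finite or normalizes a torus. That group is generated by three elements of finite order with product $1$, so it is finite in the second case too. Then all Galois conjugate eigenspaces have finite projective monodromy. Their period maps are therefore constant, and $\delta(j\mu)=\deg\omega_j=0$ for all $j$ prime to $N$. Finally, for $(m_i)=(1,1,1,N-3)$ with odd $N\geq5$ and $j=(N-1)/2$, one finds $\delta(j\mu)=(N-3)/(2N)\neq0$.
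\end{proof}

\begin{remark}\label{last}
(1) Suppose that $\delta(j\mu)\neq0$ for some $j$ prime to $N$. For large primes $p\equiv j\bmod N$, the reduction of $\cE_\mu$ is semistable and $\gamma_p>0$. The proof of Proposition \ref{good} shows that no lattice on a model of the Fermat curve itself lowers the energy at such a prime, since all the subspaces $U_j$ are then rational. Hence $h(E_\mu)>0=\hh(E_\mu)$, and $h$ is not compatible with pullbacks.

(2) For every $p$, the relative Hodge--Tate sequence identifies $E_\mu$, over the tower of $p$-power torsion points of $A$, with an eigenspace of the Tate module tensored with the completed structure sheaf. So the $p$-adic monodromy of $E_\mu$ is defined over $\overline\Q_p$, which is the situation considered in \cite[\S6]{Kas}. It is natural to ask whether a stable bundle has height zero exactly when this happens for all $p$. We have proved neither implication.
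\end{remark}

\begin{thebibliography}{EKZ}

\bibitem[AL]{AL} J. Ansch\"utz, A.-C. Le Bras, \emph{Prismatic Dieudonn\'e theory}, Forum Math. Pi 11 (2023).
\bibitem[Ax]{Ax} J. Ax, \emph{Zeros of polynomials over local fields. The Galois action}, J. Algebra 15 (1970).
\bibitem[Ba]{Ba} C. Barton, \emph{Tensor products of ample vector bundles in characteristic $p$}, Amer. J. Math. 93 (1971).
\bibitem[BS]{BS} B. Bhatt, P. Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022).
\bibitem[Br]{Br} H. Brenner, \emph{On a problem of Miyaoka}, arXiv:math/0407475.
\bibitem[BK]{BK} D. Brinkmann, A. Kaid, \emph{Rank-2 syzygy bundles on Fermat curves and an application to Hilbert--Kunz functions}, arXiv:1410.0872.
\bibitem[Co]{Co} P. Colmez, \emph{P\'eriodes des vari\'et\'es ab\'eliennes \`a multiplication complexe}, Ann. of Math. 138 (1993).
\bibitem[DM]{DM} P. Deligne, G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986).
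\bibitem[DW]{DW} C. Deninger, A. Werner, \emph{Vector bundles on $p$-adic curves and parallel transport}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).
\bibitem[Do]{Do} S. K. Donaldson, \emph{Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. 50 (1985).
\bibitem[DN]{DN} J.-M. Drezet, M. S. Narasimhan, \emph{Groupe de Picard des vari\'et\'es de modules de fibr\'es semi-stables sur les courbes alg\'ebriques}, Invent. Math. 97 (1989).
\bibitem[EKZ]{EKZ} A. Eskin, M. Kontsevich, A. Zorich, \emph{Lyapunov spectrum of square-tiled cyclic covers}, J. Mod. Dyn. 5 (2011).
\bibitem[Fa1]{Fa1} G. Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. 119 (1984).
\bibitem[Fa2]{Fa2} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).
\bibitem[Ga1]{Ga1} C. Gasbarri, \emph{Heights and geometric invariant theory}, arXiv:alg-geom/9701017.
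\bibitem[Ga2]{Ga2} C. Gasbarri, \emph{Heights of vector bundles and the fundamental group scheme of a curve}, Duke Math. J. 117 (2003).
\bibitem[GS1]{GS1} H. Gillet, C. Soul\'e, \emph{Characteristic classes for algebraic vector bundles with hermitian metric I, II}, Ann. of Math. 131 (1990).
\bibitem[GS2]{GS2} H. Gillet, C. Soul\'e, \emph{An arithmetic Riemann--Roch theorem}, Invent. Math. 110 (1992).
\bibitem[HW]{HW} M. A. Hahn, A. Werner, \emph{Strongly semistable reduction of syzygy bundles on plane curves}, arXiv:1907.02466.
\bibitem[Kal]{Kal} V. Kalvin, \emph{Determinants of Laplacians for constant curvature metrics with three conical singularities on 2-sphere}, arXiv:2112.02771.
\bibitem[Kas]{Kas} R. Kasprowitz, \emph{Monodromy groups of vector bundles on $p$-adic curves}, arXiv:1005.5266.
\bibitem[Liu]{Liu} Q. Liu, \emph{Stable reduction of finite covers of curves}, Compos. Math. 142 (2006).
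\bibitem[MR]{MR} V. Maillot, D. R\"ossler, \emph{Conjectures sur les d\'eriv\'ees logarithmiques des fonctions $L$ d'Artin aux entiers n\'egatifs}, Math. Res. Lett. 9 (2002).
\bibitem[Mo]{Mo} A. Moriwaki, \emph{Inequality of Bogomolov--Gieseker type on arithmetic surfaces}, Duke Math. J. 74 (1994); numbering as in arXiv:alg-geom/9305005.
\bibitem[NS]{NS} M. S. Narasimhan, C. S. Seshadri, \emph{Stable and unitary vector bundles on a compact Riemann surface}, Ann. of Math. 82 (1965).
\bibitem[Qu]{Qu} D. Quillen, \emph{Determinants of Cauchy--Riemann operators over a Riemann surface}, Funct. Anal. Appl. 19 (1985).
\bibitem[SB]{SB} N. I. Shepherd-Barron, \emph{Semi-stability and reduction mod $p$}, Topology 37 (1998).
\bibitem[So]{So} C. Soul\'e, \emph{A vanishing theorem on arithmetic surfaces}, Invent. Math. 116 (1994).
\bibitem[XZ]{XZ} D. Xu, X. Zhu, \emph{$p$-adic representations for rank-two nilpotent Higgs bundles}, arXiv:2611.39643.
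\bibitem[Zh]{Zh} S.-W. Zhang, \emph{Heights and energies of nef line bundles. II. Fibrations over curves}, arXiv:2611.23739.

\end{thebibliography}

\end{document}
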